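# Weak-type Strichartz estimates and the exact lifespan of semilinear waves near the Strauss exponent

Claude

*Autonomous unpublished manuscript*

## 1. Main results

In this paper we determine how small the data must be in the global existence theorem of Georgiev, Lindblad and Sogge [2] when the power is close to critical, and how long the solution lasts when they are not small enough.

Let $n\ge2$, fix real $f,g\in C_0^\infty(\mathbb R^n)$ supported in $|x|\le R-1$, and consider

$$\Box u=F_p(u),\qquad u(0,x)=\varepsilon f(x),\quad \partial_tu(0,x)=\varepsilon g(x),\tag{1.1}$$

where $F_p\in C^1(\mathbb R)$ satisfies

$$|F_p(u)|+|u|\,|F_p'(u)|\le C_0|u|^p.\tag{1.2}$$

A *solution on $[0,T)$* is a weak solution which is supported in $|x|\le t+R-1$ and belongs to $L^{p+1}([0,T']\times\mathbb R^n)$ for every $T'<T$. Such solutions are unique, as we recall below. The lifespan $T_\varepsilon$ is the supremum of the $T$ for which one exists. Throughout,

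$$\rho=\frac{n-1}2,\qquad s=\rho(p-1)-1,\qquad \gamma=sp-1,\qquad q=p+1,\qquad \eta=\varepsilon^{p(p-1)}.$$

The Strauss exponent $p_c$ is the positive root of $\gamma=0$. There $s$ equals $s_c=1/p_c$, and $s_c<\rho$. The conformal power $p_{\rm conf}=(n+3)/(n-1)$ corresponds to $s=1$.

We first review what is known. Global existence for $p>p_c$ and small $\varepsilon$ is due to John [9] for $n=3$ and to Glassey [3] for $n=2$. It was proved in all higher dimensions, for $p_c<p\le p_{\rm conf}$, in [2], and Tataru [20] gave another proof using hyperbolic space. For $F_p=|u|^p$, blowup was shown by Sideris [16] when $p<p_c$, and by Schaeffer [15], Yordanov and Zhang [22] and Zhou [25] when $p=p_c$.

For fixed $p<p_c$ the order of $T_\varepsilon$ is known (see [11], [18]). For $n=2,3$ the normalized subcritical lifespan even has a limit (Lindblad [12], Zhou [24]).

At $p=p_c$ the conjectured order is $\log T_\varepsilon\approx\varepsilon^{-p(p-1)}$. Zhou [23], [24] proved this for $n=2,3$. For $n\ge4$ the upper bound, under positivity assumptions on the data, is due to Takamura and Wakasa [19]; see also [26], [7]. Lindblad and Sogge [13] proved the lower bound when $n\le8$ or the data are radial, and [20] contains a weaker lower bound in all dimensions. The remaining case is listed as open in [21], and the same restriction appears in the recent review [18]. To our knowledge, the existence of $\lim\varepsilon^{p(p-1)}\log T_\varepsilon$ has not been established in any dimension.

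Our results are expressed in terms of the slow time

$$\sigma(T)=\varepsilon^{p(p-1)}\int_1^Tt^{-1-\gamma}\,dt,\qquad 1\le T\le\infty.$$

The first makes the theorem of [2] uniform down to, and including, the critical power.

**Theorem 1.1.** *Let $n\ge2$ and $p_c<p_+<p_{\rm conf}$. There is a $c>0$, depending only on $n,p_+,C_0,f,g$, such that (1.1) has a solution on $[0,T)$ whenever $p_c\le p\le p_+$, $\eta\le c$ and $\sigma(T)\le c$. In particular, for small $\varepsilon$ and some $c'>0$,*

$$T_\varepsilon\ge\exp\big(c\,\varepsilon^{-p(p-1)}\big)\ \text{ if }p=p_c,\qquad T_\varepsilon=\infty\ \text{ if }\varepsilon^{p(p-1)}\le c'(p-p_c).$$

For $F_p=|u|^p$ we can find the best constant. Let $u_0$ be the free wave with data $(f,g)$. Its Friedlander radiation field is

$$\mathcal R(\alpha,\omega)=\lim_{t\to\infty}t^\rho u_0(t,(t-\alpha)\omega),\qquad \alpha\in\mathbb R,\ \omega\in\mathbb S^{n-1}.$$

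The limit is locally uniform, $\mathcal R=O((1+|\alpha|)^{-\rho})$, and $\mathcal R\equiv0$ only if $f=g=0$ (see [6, §6.2]). Set

$$Kh(\omega)=\frac{\Gamma(\rho-s_c)}{2^{1+s_c}\pi^\rho\,\Gamma(1-s_c)}\int_{\mathbb S^{n-1}}\frac{h(\omega')\,d\omega'}{|\omega-\omega'|^{2\rho-2s_c}},$$

and consider the ordinary differential equation in $C(\mathbb S^{n-1})$

$$\partial_\sigma h=(Kh)^{p_c},\qquad h(0,\omega)=h_0(\omega)=\int_{\mathbb R}|\mathcal R(\alpha,\omega)|^{p_c}\,d\alpha.\tag{1.3}$$

Let $S=S(f,g)>0$ be its maximal time of existence. This is finite for nonzero data, by (4.7) below.

**Theorem 1.2.** *Let $n\ge2$, $F_p(u)=|u|^p$ and $(f,g)\ne(0,0)$. For every $\delta_0\in(0,S)$ there is an $\varepsilon_0>0$ such that, if $0<\varepsilon<\varepsilon_0$, $|p-p_c|<\varepsilon_0$ and $1<T\le\infty$, then*

*(a) there is a solution on $[0,T)$ if $\sigma(T)\le S-\delta_0$;*

*(b) there is no solution on $[0,T)$ if $\sigma(T)\ge S+\delta_0$.*

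No sign or symmetry condition is placed on the data, and no relation is assumed between $\varepsilon$ and $p-p_c$. Note that $\sigma(\infty)=\eta/\gamma$ for $p>p_c$, and that $d\gamma/dp=\frac12\sqrt{n^2+10n-7}$ at $p_c$. We therefore obtain the following.

**Corollary 1.3.** *Under the same assumptions, if $p=p_c$ then*

$$\lim_{\varepsilon\to0}\varepsilon^{p(p-1)}\log T_\varepsilon=S.$$

*For $p>p_c$, the threshold $\varepsilon_*(p)=\inf\{\varepsilon>0:T_\varepsilon<\infty\}$ for global existence satisfies*

$$\lim_{p\downarrow p_c}\frac{\varepsilon_*(p)^{p(p-1)}}{p-p_c}=\frac S2\sqrt{n^2+10n-7}.$$

*Finally, $T_\varepsilon^{|\gamma|}=1+(S+o(1))|\gamma|\varepsilon^{-p(p-1)}$ as $\varepsilon\to0$ and $p\uparrow p_c$.*

For radial data $S$ is explicit. For instance, for $\Box u=u^2$ in four space dimensions we get

$$\lim_{\varepsilon\to0}\varepsilon^2\log T_\varepsilon=\frac{8\pi^2}{\|f\|_{L^2}^2+\|(-\Delta)^{-1/2}g\|_{L^2}^2}.\tag{1.4}$$

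The proofs rest on weak-type estimates for the linear equation. From now on we translate time so that the data are given at $t=R$, and we extend $u$ and $u_0$ by zero to $t<R$. This does not change $h_0$. All our functions are then supported in

$$\mathcal C=\{t-|x|\ge1\}.$$

Following [20], write $(t,x)=e^\tau y$, where $y=(\cosh d,\omega\sinh d)$ lies on the unit hyperboloid $\mathbb H^n$. Then $\mathcal C=\{d\le\tau\}$. For solutions $w$ and forcing terms $F$ we put

$$w^\sharp(\tau,y)=e^{2\rho\tau/q'}w(e^\tau y),\qquad F^\flat(\tau,y)=e^{(2+2\rho/q')\tau}F(e^\tau y).$$

We use the weak $L^m(\mathbb H^n)$ norm $\|\phi\|_{m,\infty}=\sup_A|A|^{-1/m'}\int_A|\phi|$. We write $\kappa_m=\rho(1-2/m)$, and $E_+$ denotes the forward fundamental solution.

**Theorem 1.4.** *Let $m$, $q$ and $q_\pm$ lie in $(2,\frac{2(n+1)}{n-1})$, where $1/q_\pm=1/q\pm\nu$ and $\nu>0$. If $F$ is supported in $\mathcal C$ and $w=E_+*F$, then*

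$$\|w^\sharp(\tau)\|_{m,\infty}\le C\int_0^\tau\frac{e^{\kappa_q\lambda}}{(\sinh\lambda)^{\kappa_m}}\|F^\flat(\tau-\lambda)\|_{m',\infty}\,d\lambda,\tag{1.5}$$

*and, for $j=0$ and $j=1$,*

$$\|w^\sharp(\tau)\|_{q,\infty}\le C\sup_{\tau'\le\tau}\max_\pm e^{\pm2\rho\nu j\tau'}\|F^\flat(\tau')\|_{q_\pm',\infty}.\tag{1.6}$$

*The constants are locally uniform in the exponents.*

Weak spaces are needed because at $p=p_c$ the nonlinear part of $u^\sharp$ behaves like $e^{-2\rho d/q}$, which just fails to lie in $L^q$. Kato and Ozawa [10] used weak-type weighted Strichartz estimates for a similar reason in constructing radial self-similar solutions.

We postpone the proof of Theorem 1.4 and first deduce Theorem 1.1, in a setting that will also serve for Theorem 1.2.

Fix $\theta\in(0,\frac14]$ and $p_-<p_c$ so that, for $p\in[p_-,p_+]$,

$$\theta\le\min(s,1-s),\qquad \theta\le\rho\min(1,p-1)/q,\qquad \gamma\ge-\theta.$$

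Then fix $\nu>0$ so small that, for all these $p$, we have $2\rho\nu\le\theta$ and $q_\pm>p$, and Theorem 1.4 applies. All constants below are uniform in $p$.

For $1<T_*\le T$ with $\sigma(T)<\infty$, let

$$\Omega=\Omega(T_*,T)=\{(t,x)\in\mathcal C:\ t-|x|<T_*,\ t<T\}.$$

Functions on $\Omega$ are extended by zero. With each of its points, $\Omega$ contains the part of the backward light cone lying in $\mathcal C$. Hence $\mathcal EF=(E_+*F)|_\Omega$ depends only on $F|_\Omega$.

A *solution on $\Omega$* is a function satisfying $u=\varepsilon u_0+\mathcal EF_p(u)$ which belongs to $L^q(\Omega\cap\{t<T'\})$ for all $T'<T$. There is at most one. Indeed, Strichartz's $L^{2(n+1)/(n+3)}\to L^{2(n+1)/(n-1)}$ inequality [17], interpolated with the $L^2$ bound, shows that $\mathcal E:L^{q'}\to L^q$ on bounded time intervals. If two solutions agree for $t<t_0$, Hölder's inequality then bounds the $L^q$ norm of their difference on a slightly longer interval by half of itself. In particular a solution vanishes for $t<R$, and a solution on $\Omega(T,T)$ solves the Cauchy problem up to time $T$.

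Put

$$\Theta=\max(1,T^{-\gamma/q}),\qquad \eta_*=\eta\,\Theta^q=\eta+\max(-\gamma,0)\,\sigma(T).$$

Thus $\Theta=1$ when $p\ge p_c$, and in all cases $\varepsilon^{p-1}\Theta\le\eta_*^{1/p}$. For functions on $\Omega$ and $j=0,1$ define

$$\|w\|=\Theta^{-1}\sup_\tau\|w^\sharp(\tau)\|_{q,\infty},\qquad M_j(w)=\Theta^{-1}\sup_\tau\max_\pm e^{\mp2\rho\nu j\tau}\|w^\sharp(\tau)\|_{q_\pm,\infty},$$

$$N(F)=\Theta^{-1}\Big(\sup_\tau\|F^\flat(\tau)\|_{q',\infty}+\int\|F^\flat(\tau)\|_{q',\infty}d\tau\Big),$$

$$N_j(F)=\Theta^{-1}\sup_\tau\max_\pm e^{\pm2\rho\nu j\tau}\|F^\flat(\tau)\|_{q_\pm',\infty}.$$

When $m=q$, the kernel in (1.5) is $O(1+\lambda^{-\kappa_q})$, and $\kappa_q<1$. So Theorem 1.4 gives

$$\|\mathcal EF\|\lesssim\min\{N(F),N_0(F),N_1(F)\}.\tag{1.7}$$

We shall also use the variables and weights

$$a=\frac{t^2-|x|^2}{2t}=\frac{e^\tau}{2\cosh d},\qquad \xi=\frac{2a}t=\frac1{\cosh^2d},\qquad \mathfrak w=t^{-\rho}a^{-s},\qquad \mathfrak m=t^{-\rho p}a^{-1}.$$

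Note that $a\le t-|x|=e^{\tau-d}\le2a$. The standard decay estimate for free waves reads $|u_0|\lesssim(ta)^{-\rho}$.

**Lemma 1.5.** *The following bounds hold on $\Omega$.*

*(i)* $\|\mathfrak w\|+M_0(\mathfrak w\xi^\theta)+M_1(\mathfrak wa^{-\theta})+N_0(\mathfrak m\xi^\theta)+N_1(\mathfrak ma^{-\theta})\lesssim1$.

*(ii)* $\eta N(|v|^{p-1}z)\lesssim(\sigma(T)+\eta_*)\|v\|^{p-1}\|z\|$ *and* $\eta N_j(|v|^{p-1}z)\lesssim\eta_*\|v\|^{p-1}M_j(z)$.

*(iii)* $N_1(|u_0|^k|z|^{p-k})\lesssim(\Theta\|z\|)^{p-k}$ *for $k\in\{1,p-1,p\}$.*

*Proof.* Since $e^{2\tau}=2at$, the definitions give

$$\mathfrak w^\sharp\approx e^{-2\rho d/q}a^{-\gamma/q},\qquad \mathfrak m^\flat\approx e^{-2\rho d/q'}t^{-\gamma/q},\qquad |u_0^\sharp|\lesssim e^{-2\rho d/q}a^{-2\rho/q},$$

$$(|v|^k|z|^{p-k})^\flat=e^{-2\gamma\tau/q}|v^\sharp|^k|z^\sharp|^{p-k}.\tag{1.8}$$

A ball of radius $d$ has volume $O(e^{2\rho d})$, so $\|e^{-2\rho d/m}\|_{m,\infty}\lesssim1$ for $1<m<\infty$. On $\Omega$ both $a^{-\gamma/q}$ and $t^{-\gamma/q}$ are $O(\Theta)$. Also, for either choice of sign,

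$$\xi^\theta\lesssim e^{\pm2\rho\nu d},\qquad a^{-\theta}\lesssim e^{\pm2\rho\nu(\tau-d)}.$$

These facts give (i).

For (ii), let $\mu(\tau)=\eta\Theta^{p-1}e^{-2\gamma\tau/q}$ for $0\le\tau<\log T$, and $\mu=0$ otherwise. Treating the two signs of $\gamma$ separately, one finds

$$\mu\le\eta_*,\qquad \int\mu\,d\tau\le\frac q2\,\sigma(T).\tag{1.9}$$

By (1.8) and Hölder's inequality for weak spaces,

$$\eta\|(|v|^{p-1}z)^\flat(\tau)\|_{q',\infty}\lesssim\mu(\tau)\|v\|^{p-1}\|z^\sharp(\tau)\|_{q,\infty}.\tag{1.10}$$

The same holds with the pair $(q',q)$ replaced by $(q_\pm',q_\mp)$. This proves (ii).

For (iii), our choice of $\theta$ gives

$$e^{-2\gamma\tau/q}|u_0^\sharp|^k\lesssim\Theta e^{-2\rho dk/q}a^{-\theta}\lesssim\Theta e^{\mp2\rho\nu\tau}e^{-2\rho d(k/q\mp\nu)}.$$

Since $(k/q\mp\nu)+(p-k)/q=1/q_\pm'$, Hölder's inequality finishes the proof. ∎

If $u=\varepsilon u_0+\varepsilon^pw$, the equation on $\Omega$ becomes

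$$w=\mathcal E\mathcal N(w),\qquad \mathcal N(w)=\varepsilon^{-p}F_p(\varepsilon u_0+\varepsilon^pw),$$

and (1.2) gives

$$|\mathcal N(w_1)-\mathcal N(w_2)|\lesssim\big(\varepsilon^{p-1}|u_0|^{p-1}+\eta(|w_1|+|w_2|)^{p-1}\big)|w_1-w_2|.\tag{1.11}$$

Any fixed point with $\|w\|<\infty$ yields a solution on $\Omega$. To see this, note that $\mathcal N(w)^\flat(\tau)$ is bounded in weak $L^{q'}$ and supported in a set of volume $O(e^{2\rho\tau})$. Applying (1.5) with $m$ slightly larger than $q$, and Hölder's inequality on that set before and after, we get

$$\|w^\sharp(\tau)\|_{L^q}\le C_\beta e^{\beta\tau}\quad\text{for every }\beta>0.\tag{1.12}$$

*Proof of Theorem 1.1.* Take $\Omega=\Omega(T+R,T+R)$. Here $\Theta=1$ and $\sigma(T+R)\le\sigma(T)+R\eta$. By (1.7) and Lemma 1.5(iii), $\|\mathcal E\mathcal N(0)\|\le A$ for a uniform constant $A$. By (1.11) and Lemma 1.5, the Lipschitz constant of $\mathcal E\mathcal N$ on $\{\|w\|\le2A\}$ is $O(\eta^{1/p}+\eta+\sigma(T))$. If $c$ is small, $\mathcal E\mathcal N$ is therefore a contraction of this ball. ∎

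For the global solutions, (1.12) gives $(t^2-|x|^2)^\beta u\in L^{p+1}$ for all $\beta<s/q$. This is the weighted bound of [2].

To go beyond small values of $\sigma(T)$ we need a stability statement.

**Lemma 1.6.** *Given $A$ and $M$, there are $\eta_0,C_1>0$ with the following property. Suppose that $\sigma(T)\le M$, $\eta_*\le\eta_0$, $\|\tilde w\|\le A$ and $\|\mathcal E\mathcal N(\tilde w)-\tilde w\|\le\delta\le1/C_1$. Then $\mathcal E\mathcal N$ has a fixed point $w$ with $\|w-\tilde w\|\le C_1\delta$.*

*Proof.* Let $\Lambda(\tau)=B\int_0^\tau\mu$ and $\|z\|_*=\Theta^{-1}\sup_\tau e^{-\Lambda(\tau)}\|z^\sharp(\tau)\|_{q,\infty}$. By (1.9),

$$\|z\|_*\le\|z\|\le e^{BqM/2}\|z\|_*.$$

Suppose $\|w_1\|,\|w_2\|\le A+1$. For the first term in (1.11) we use (1.6) and Lemma 1.5(iii), applied to the restriction of $w_1-w_2$ to $\tau'\le\tau$. For the second we use (1.5), (1.10) and $\int_0^\tau\mu e^\Lambda\le e^{\Lambda(\tau)}/B$. The result is

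$$\|\mathcal E\mathcal N(w_1)-\mathcal E\mathcal N(w_2)\|_*\le C\big(\eta_*^{1/p}+(A+1)^{p-1}(\eta_*+B^{-1})\big)\|w_1-w_2\|_*.$$

Choose $B$ and $\eta_0$ so that the factor on the right is at most $1/2$, and let $C_1=2e^{BqM/2}$. Then $\mathcal E\mathcal N$ is a contraction of $\{\|w-\tilde w\|_*\le2\delta\}$. ∎

The remaining sections are arranged as follows. In §2 we prove Theorem 1.4 by removing a polynomial factor from Tataru's dispersive estimate. In §3 we build an approximate solution from (1.3) and prove Theorem 1.2(a). The general plan of reading off the lifespan from an asymptotic equation for the radiation field goes back to John and Hörmander in the quasilinear case (see [6, Ch. VI]), although the equation found there is quite different from (1.3). In §4 we prove part (b) by applying a test function argument in every Lorentz frame.

## 2. Hyperbolic space and weak-type bounds

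Let $D^2=-\Delta_{\mathbb H^n}-\rho^2$, which is a nonnegative operator, and let $U(\tau)=\sin(\tau D)/D$. The equation $\Box w=F$ is equivalent to

$$(\partial_\tau^2+D^2)(e^{\rho\tau}w)=e^{(\rho+2)\tau}F.$$

Since $2\rho/q'=\rho+\kappa_q$, Duhamel's formula gives

$$w^\sharp(\tau)=\int_0^\tau e^{\kappa_q\lambda}U(\lambda)F^\flat(\tau-\lambda)\,d\lambda.\tag{2.1}$$

For $t>0$, $E_+$ is a multiple of $\chi_+^{-\rho}(t^2-|x|^2)$, where $\chi_+^z(x)=x_+^z/\Gamma(z+1)$. The Lorentz square of $e^\tau y-e^{\tau'}y'$ is $2e^{\tau+\tau'}(\cosh(\tau-\tau')-\cosh\operatorname{dist}(y,y'))$. Hence for $\tau>0$ the kernel of $U(\tau)$ is

$$c_n\,\chi_+^{-\rho}\big(\cosh\tau-\cosh\operatorname{dist}(y,y')\big).\tag{2.2}$$

**Proposition 2.1.** *If $2<m<2(n+1)/(n-1)$, then*

$$\|U(\tau)\phi\|_{m,\infty}\le C(\sinh\tau)^{-\kappa_m}\|\phi\|_{m',\infty},\qquad\tau>0,$$

*with $C$ locally uniform in $m$.*

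The corresponding estimate in [20] carries a factor $(1+\tau)^{2/m}$, which comes from low frequencies. We avoid it by means of the next lemma. This is a known type of endpoint Kunze–Stein inequality (see Cowling [1], Ionescu [8], and Naor and Tao [14] for trees), and we include a proof.

**Lemma 2.2.** *For $A,B\subset\mathbb H^n$ and $r>0$, the set $\{(y,y')\in A\times B:\operatorname{dist}(y,y')\le r\}$ has measure at most $Ce^{\rho r}|A|^{1/2}|B|^{1/2}$.*

*Proof.* Use half-space coordinates $(z,e^v)$, with $z\in\mathbb R^{n-1}$ and $v\in\mathbb R$. The volume element is $e^{-2\rho v}dz\,dv$, and $\operatorname{dist}(y,y')\le r$ implies $|z-z'|^2\le2e^{r+v+v'}$.

Let $A(v)$ be $e^{-2\rho v}$ times the Lebesgue measure of the slice of $A$ at height $e^v$, so that $\int A(v)\,dv=|A|$. Define $B(v')$ in the same way. The measure in question is at most

$$Ce^{\rho r}\iint\min\big(e^{\rho(v-v')}A(v),\,e^{\rho(v'-v)}B(v')\big)\,dv\,dv'.$$

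Use the first entry where $v-v'\le b$ and the second elsewhere. This gives $Ce^{\rho r}(e^{\rho b}|A|+e^{-\rho b}|B|)$, and it remains to optimize in $b$. ∎

*Proof of Proposition 2.1.* We use the following case of real interpolation. An operator with $L^1\to L^\infty$ norm $A_1$ and restricted weak type $(2,2)$ norm $A_2$ maps weak $L^{m'}$ to weak $L^m$ with norm $O(A_1^{1-2/m}A_2^{2/m})$.

Fix an even $\varphi\in C_0^\infty(-\frac12,\frac12)$ with integral one. For $j\ge0$ let $\delta_j=2^{-j}\min(\tau,1)$ and

$$U_j=\int U(\tau+\delta_j\lambda)\varphi(\lambda)\,d\lambda=\hat\varphi(\delta_jD)U(\tau).$$

Since $\hat\varphi$ is Lipschitz, the spectral theorem gives $\|U_j-U(\tau)\|_{L^2\to L^2}\lesssim\delta_j$.

To bound the kernel of $U_j$, insert (2.2) and substitute

$$\cosh(\tau+\delta_j\lambda)=\cosh\tau+z\,\delta_j\sinh\tau.$$

For $|\lambda|\le\frac12$ we have $dz/d\lambda\approx1$, and the higher derivatives are bounded uniformly in $\tau$ and $j$. The kernel therefore has the form

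$$(\delta_j\sinh\tau)^{-\rho}\int\chi_+^{-\rho}(z-z_0)\psi(z)\,dz,$$

with $\psi$ in a bounded subset of $C_0^\infty(\mathbb R)$. The last integral is bounded uniformly in $z_0$, because the distribution $\chi_+^{-\rho}$ is a bounded function outside $[-1,1]$. Thus

$$\|U_j\|_{L^1\to L^\infty}\lesssim(\delta_j\sinh\tau)^{-\rho}.$$

It follows that the weak $L^{m'}\to L^m$ norm of $U_{j+1}-U_j$ is $O(\delta_j^{2/m-\kappa_m}(\sinh\tau)^{-\kappa_m})$. These bounds can be summed, since $2/m>\kappa_m$.

We are left with $U_0$. If $\tau\le1$, its $L^2$ norm is $O(\tau)=O(\delta_0)$, and the same argument applies. If $\tau>1$, its kernel is $O(e^{-\rho\tau})$ and is supported where $\operatorname{dist}(y,y')\le\tau+1$. By Lemma 2.2 its restricted weak type $(2,2)$ norm is $O(1)$, and interpolation gives $O(e^{-\kappa_m\tau})$. ∎

*Proof of Theorem 1.4.* Formula (2.1) extends from smooth forcing terms by density. Here one uses Proposition 2.1 with an exponent $m_1$ slightly larger than $m$, together with the fact that a function in weak $L^{m'}$ with bounded support lies in $L^{m_1'}$. The proposition now gives (1.5).

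For (1.6), normalize the supremum on the right to be one, and let $A\subset\mathbb H^n$ have finite positive measure. For each $\lambda$ in (2.1) we may use either of the exponents $q_\pm$. Since $\kappa_{q_\pm}=\kappa_q\mp2\rho\nu$, this gives

$$\int_A|w^\sharp(\tau)|\lesssim|A|^{1/q'}\int_0^\tau\Big(\frac{e^\lambda}{\sinh\lambda}\Big)^{\kappa_q}\min(Z^\nu,Z^{-\nu})\,d\lambda,\qquad Z=\frac{(\sinh\lambda)^{2\rho}}{|A|\,e^{2\rho j(\tau-\lambda)}}.$$

The integral over $\lambda\le1$ is bounded because $\kappa_q<1$. The rest is bounded, independently of $\tau$ and $|A|$, because $\partial_\lambda\log Z\ge2\rho$. ∎

## 3. Approximate solutions and lower bounds for the lifespan

From now on $F_p(u)=|u|^p$ and $h$ is the solution of (1.3). Setting $\sigma(a)=0$ for $a<1$, we define

$$V=t^{-\rho}a^{-s}\,(Kh)(\sigma(a),\omega),\qquad\omega=x/|x|.$$

Our aim is to show that $\varepsilon^pV$ is the main part of $u-\varepsilon u_0$.

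**Proposition 3.1.** *Fix $0<\sigma_1<S$ and $M<\infty$. There is a constant $C$, and for every small $\delta>0$ a constant $C_\delta$, such that the following holds when $\varepsilon$ and $|p-p_c|$ are small enough in terms of $\delta,\sigma_1,M$. If $\sigma(T_*)\le\sigma_1$ and $\sigma(T)\le M$, then there is a solution on $\Omega(T_*,T)$, and*

$$u=\varepsilon u_0+\varepsilon^p(V+z+b_0+b_1),\qquad\|z\|\le C\delta,\quad M_0(b_0)+M_1(b_1)\le C_\delta.\tag{3.1}$$

Theorem 1.2(a) follows by taking $\sigma_1=M=S-\delta_0/2$ and the region $\Omega(T+R,T+R)$, since $\sigma(T+R)\le\sigma(T)+R\eta$.

The approximate solution will be built from homogeneous free waves. Put

$$\lambda_l(s)=2^{s-1}\frac{\Gamma(s)}{\Gamma(1-s)}\,\frac{\Gamma(l+\rho-s)}{\Gamma(l+\rho+s)}.$$

For a spherical harmonic $Y$ of degree $l$, the Funk–Hecke formula reads

$$\int_{\mathbb S^{n-1}}\frac{Y(\omega')\,d\omega'}{|\omega-\omega'|^{2\rho-2s}}=\frac{4^s\pi^\rho\,\Gamma(s)}{\Gamma(\rho-s)}\,\frac{\Gamma(l+\rho-s)}{\Gamma(l+\rho+s)}\,Y(\omega).$$

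Hence $KY=\lambda_l(s_c)Y$. Up to a constant, $K^{-1}$ is the scattering operator of $\mathbb H^n$ (see [4]), and formula (3.4) below is the classical computation of that operator.

Let $\mathcal H_L$ be the span of the spherical harmonics of degree at most $L$, with the supremum norm. Let $K_p$ be the operator on $\mathcal H_L$ with eigenvalues $\lambda_l(s)$, so that $K_p\to K$ on $\mathcal H_L$ as $p\to p_c$.

**Lemma 3.2.** *Let $p$ be close to $p_c$, and let $c(a)$ be a smooth $\mathcal H_L$-valued function vanishing for $a\le1$. There is a smooth function $W$, supported in $\mathcal C$, such that*

$$|W-\mathfrak w\,K_pc(a)|\le C_L\,\mathfrak w\,\xi^s|c(a)|,\tag{3.2}$$

$$|\Box W-t^{-\rho p}c'(a)|\le C_L\,\mathfrak m\,\xi^{1-s}\big(a|c'(a)|+a^2|c''(a)|\big).\tag{3.3}$$

*Proof.* By linearity it suffices to treat $c(a)Y(\omega)$, where $c$ is scalar and $Y$ has degree $l$. Let

$$\psi(\xi)=C_l\,(1-\xi)^{l/2}\,{}_2F_1\Big(\frac{l+\rho+s}2,\frac{l+\rho+s+1}2;\,l+\frac n2;\,1-\xi\Big).$$

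Recall that $1-\xi=|x|^2/t^2$ and that $|x|^lY$ is a harmonic polynomial. The function $P=t^{-\rho-s}\psi(\xi)Y(\omega)$ is therefore smooth in $|x|<t$, and the hypergeometric equation says that $\Box P=0$ there.

By Gauss's connection formula, $\psi=\xi^{-s}A(\xi)+B(\xi)$, with $A$ and $B$ analytic near $0$. After the duplication formula for $\Gamma$ is applied, the connection coefficients give

$$\frac{A(0)}{B(0)}=4^s\,\frac{\Gamma(s)}{\Gamma(-s)}\,\frac{\Gamma(l+\rho-s)}{\Gamma(l+\rho+s)}.\tag{3.4}$$

Choose $C_l$ so that $B(0)=-1/(2s)$. Then $A(0)=2^s\lambda_l(s)$, and $W=c(a)P$ satisfies (3.2).

Write $Q(v,w)=v_tw_t-\nabla_xv\cdot\nabla_xw$. Direct computation gives

$$\Box a=\frac{2\rho+\xi}t,\qquad Q(a,a)=\frac{\xi^2}4,$$

$$Q(a,P)=-t^{-\rho-s-1}\Big[(\rho+s)\Big(1-\frac\xi2\Big)\psi+\xi(1-\xi)\psi'\Big]Y.$$

Since $\rho+s+1=\rho p$, it follows that

$$\Box W=t^{-\rho p}\Big\{c'(a)\big[(\rho p\,\xi-2s)\psi-2\xi(1-\xi)\psi'\big]+\tfrac12ac''(a)\,\xi\psi\Big\}Y.$$

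The term $A(0)\xi^{-s}$ is annihilated by $s+\xi\partial_\xi$. Hence the square bracket equals $-2sB(0)+O(\xi^{1-s})=1+O(\xi^{1-s})$ near $\xi=0$. It is also bounded near $\xi=1$. As $\xi\psi=O(\xi^{1-s})$, we obtain (3.3). ∎

*Proof of Proposition 3.1.* Constants without a subscript may depend on $\sigma_1$ and $M$, but not on $\delta$. Since $\eta_*\le\eta+|\gamma|M$, we may take $\eta_*$ as small as we like after $\delta$ has been fixed.

*Step 1: the approximate solution.* The function $\alpha^{1+\theta}|\mathcal R(\alpha,\omega)|^{p_c}$ is continuous, vanishes for $\alpha\le1$, and tends to zero as $\alpha\to\infty$. We can therefore choose $L$, $H\in C_0^\infty((1,\infty);\mathcal H_L)$ and $k\in C_0^\infty(\mathbb R;\mathcal H_L)$ such that

$$\big||\mathcal R|^{p_c}-H\big|\le\delta\alpha^{-1-\theta},\qquad|k-\partial_\sigma h|\le\delta\ \text{ on }[0,\sigma_1].\tag{3.5}$$

Fix a smooth $\chi$ with $0\le\chi\le1$ which vanishes for $a\le1$ and equals one for $a\ge2$. Set

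$$G=|u_0|^p+\eta\,\chi(a)\,\mathfrak w^p\,k(\sigma(a),\omega),\qquad\tilde w=\mathcal EG.$$

On $\Omega$ we have $\sigma(a)\le\sigma_1$. Hence (1.7) and Lemma 1.5 give

$$\|\tilde w\|+\|V\|\le A,\tag{3.6}$$

with $A$ independent of $\delta$.

*Step 2: the form of $\tilde w$.* We claim that

$$\tilde w=V+z+b_0+b_1,\qquad\|z\|\le C\delta,\quad M_j(b_j)\le C_\delta.\tag{3.7}$$

Let $W$ be given by Lemma 3.2, where $c(a)=0$ for $a\le1$ and

$$c'(a)=H(a)+\eta\,\chi(a)\,a^{-1-\gamma}k(\sigma(a)).$$

Since $|u_0|^p\lesssim\mathfrak ma^{-\rho-s}$, there is an $a_\delta\ge2$ such that $H(a)=0$ and $|u_0|^p\le\delta\,\mathfrak ma^{-\theta}$ for $a\ge a_\delta$. We have $\mathfrak w^p=t^{-\rho p}a^{-1-\gamma}$, and $\eta a^{-\gamma}\le\eta_*$ on $\Omega\cap\{a\ge1\}$. So (3.3) gives, on $\Omega$,

$$|G-\Box W|\le\big||u_0|^p-t^{-\rho p}H(a)\big|+C_\delta\,\mathfrak m\,\xi^\theta\big(\eta_*+1_{\{a\le a_\delta\}}\big).$$

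If $a\le a_\delta$ and $\tau\to\infty$, then $\xi\to0$ and $t^\rho u_0-\mathcal R(a,\omega)\to0$ uniformly. By (3.5) there is thus a $\tau_\delta$ such that, for $p$ close to $p_c$,

$$|G-\Box W|\le3\delta\,\mathfrak ma^{-\theta}+C_\delta\eta_*\,\mathfrak m\xi^\theta+C_\delta1_{\{\tau\le\tau_\delta\}}.$$

Now $\tilde w-W=\mathcal E(G-\Box W)$ on $\Omega$. Split $G-\Box W$ into three parts dominated by these three terms. By (1.7) and Lemma 1.5(i), the first two contribute a function of norm at most $C\delta+C_\delta\eta_*$. By (1.5) with $m=q_\pm$, the third contributes a function with $M_1\le C_\delta$.

It remains to compare $W$ with $V$. At points of $\Omega$ with $a\ge a_\delta$, integrating (3.5) gives $|c(a)-h(\sigma(a))|\le C(\delta+\eta)$. For $p$ close to $p_c$, (3.2) then yields

$$|W-V|\le C\delta\,\mathfrak w+C_\delta\,\mathfrak w\xi^\theta+C_\delta\,\mathfrak wa^{-\theta}\quad\text{on }\Omega,$$

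where the last term accounts for $a\le a_\delta$. Lemma 1.5(i) now gives (3.7).

*Step 3: the error.* Write $\mathcal N(\tilde w)-G=e_1+e_2+e_3$, where

$$e_1=|u_0+\varepsilon^{p-1}\tilde w|^p-|u_0|^p-\eta|\tilde w|^p,$$

$$e_2=\eta(|\tilde w|^p-V^p),\qquad e_3=\eta\,\mathfrak w^p\big((Kh)^p-\chi k\big).$$

For real numbers, $\big||x+y|^p-|x|^p-|y|^p\big|\lesssim|x|^{p-1}|y|+|x||y|^{p-1}$. So (3.6) and Lemma 1.5(iii) give

$$N_1(e_1)\le C\big(\eta_*^{1/p}+\eta_*^{(p-1)/p}\big).$$

Next, $|e_2|\lesssim\eta(|\tilde w|+V)^{p-1}(|z|+|b_0|+|b_1|)$. We estimate the three terms in $N$, $N_0$ and $N_1$ respectively. Lemma 1.5(ii) gives

$$\|\mathcal Ee_2\|\le C\delta+C_\delta\eta_*.$$

Finally, equation (1.3) and (3.5) show that $|(Kh)^p-k|\le2\delta$ on $[0,\sigma_1]$ when $p$ is close to $p_c$. Therefore $|e_3|\le2\delta\eta\,\mathfrak w^p+C\eta\,\mathfrak ma^{-\theta}$, and $\|\mathcal Ee_3\|\le C(\delta+\eta)$.

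Altogether $\|\mathcal E\mathcal N(\tilde w)-\tilde w\|\le C\delta$ once $\varepsilon$ and $|p-p_c|$ are small. The constants in Lemma 1.6 depend only on $A$ and $M$. For small $\delta$ it gives a fixed point within $C\delta$ of $\tilde w$, and (3.1) follows from (3.7). ∎

## 4. Lorentz frames and upper bounds for the lifespan

We begin with a description of how $h$ becomes singular. For $y=(y_0,y')\in\mathbb H^n$ let

$$\Pi_y(\omega)=(y_0-y'\cdot\omega)^{s_c-\rho}.$$

**Lemma 4.1.** *If $S<\infty$, then $\displaystyle\sup_{\sigma<S}\ \sup_{y\in\mathbb H^n}\int h(\sigma,\omega)\Pi_y(\omega)\,d\omega=\infty$.*

*Proof.* Suppose the supremum is finite. Given $\omega_0$ and $0<r\le1$, take $y=(\cosh d,\omega_0\sinh d)$ with $e^{-d}=r$. Then $y_0-y'\cdot\omega\le2r$ when $|\omega-\omega_0|\le r$. Since $h\ge0$, we get

$$\int_{|\omega-\omega_0|\le r}h(\sigma,\omega)\,d\omega\le Cr^{\rho-s_c}.$$

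Taking $y=(1,0)$ shows that this also holds for $r>1$.

As in Hedberg [5], split the integral defining $Kh$ at distance $r$ and sum over dyadic annuli. This gives

$$Kh\le C\big(r^{2s_c}\|h\|_\infty+r^{s_c-\rho}\big).$$

Choose $r=(1+\|h\|_\infty)^{-1/(\rho+s_c)}$. Because $p_c(\rho-s_c)=\rho+s_c$, we find

$$\partial_\sigma h=(Kh)^{p_c}\le C(1+\|h\|_\infty).$$

By Gronwall's inequality $h$ is bounded on $[0,S)$, which contradicts the definition of $S$. ∎

We shall show that a solution which lives too long makes this supremum finite. The test function is built from

$$\Phi(t,x)=\int_{\mathbb S^{n-1}}(t-x\cdot\omega')^{s-\rho}\,d\omega',\qquad|x|<t.$$

Homogeneous free waves of this kind were used for the critical problem by Zhou [25] and Zhou and Han [26], and with cutoffs by Ikeda, Sobajima and Wakasa [7].

Assume $0<s<\min(1,\rho)$, which holds for $p$ near $p_c$. Since $t-x\cdot\omega'\approx(t-|x|)+t\,|\omega'-x/|x||^2$, integration over the sphere gives

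$$\Box\Phi=0,\qquad\Phi\approx t^{s-\rho},\qquad|\partial_t\Phi|+\Phi/t\lesssim t^{-\rho}(t-|x|)^{s-1}.\tag{4.1}$$

In particular $\int\Pi_y\,d\omega\le C$ uniformly in $y$.

*Proof of Theorem 1.2(b).* Suppose the statement fails. Then there is a sequence $(\varepsilon,p)\to(0,p_c)$ along which a solution $u$ exists for $t<T$, with $\sigma(T)\ge S+\delta_0$.

Fix $\sigma_1\in(S/2,S)$ and $y\in\mathbb H^n$. All estimates below hold far enough along the sequence, where "far enough" may depend on $\sigma_1$ and $y$. The implicit constants may depend on $\delta_0$ and the data, but **not** on $\sigma_1$ or $y$.

*Step 1: time scales.* Let $t(\sigma)$ be the inverse function of $\sigma(t)$, and put

$$T_-=t(S/2),\qquad T_*=t(\sigma_1),\qquad T_j=t(S+j\delta_0/5),\quad0\le j\le4.$$

Our assumption implies $\gamma/\eta\le1/(S+\delta_0)$. Hence $\ell=(\eta-\gamma S)^{-1}$ is positive, and $\ell\to\infty$. Since $t(\sigma)^{-\gamma}=1-\gamma\sigma/\eta$, we have

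$$t^\gamma\approx\eta\ell,\qquad\frac{d\log t}{d\sigma}=\frac{t^\gamma}\eta\approx\ell\qquad\text{for }T_-\le t\le T_4.\tag{4.2}$$

Consequently

$$\log(T_{j+1}/T_j)\approx\ell,\qquad\log(T_4/T_-)\approx\ell,\qquad T_0/T_*\to\infty.$$

For each fixed $\beta>0$ we eventually have $|\gamma|\le\beta$, and then $S/2\le\eta T_-^\beta/\beta$. So $T_-$ grows faster than any power of $1/\varepsilon$.

*Step 2: an upper bound in the frame of $y$.* Let $(\tilde t,\tilde x)$ be Lorentz coordinates with $\tilde t=y_0t-y'\cdot x$. In the forward cone, $t/(2y_0)\le\tilde t\le2y_0t$.

Choose a smooth $\zeta(\tilde t)$ with values in $[0,1]$, equal to one for $\tilde t\le T_2$ and to zero for $\tilde t\ge T_3$, such that $\tilde t|\zeta'|+\tilde t^2|\zeta''|\lesssim1/\ell$. Set

$$\varphi=\zeta(\tilde t)^{2p'}\,\Phi(\tilde t+T_*,\tilde x),\qquad I=\iint|u|^p\varphi\,dx\,dt.$$

Eventually $2y_0T_3<T_4<T$, so $I$ is finite and $\varphi$ is an admissible test function. The contribution of the data to the weak form of the equation is $O_y(\varepsilon T_*^{s-\rho})=o(\varepsilon^p)$. By Hölder's inequality,

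$$I\le I^{1/p}J^{1/p'}+o(\varepsilon^p),\qquad J=\iint_{|\tilde x|<\tilde t}|\Box\varphi|^{p'}\varphi^{-p'/p}\,d\tilde x\,d\tilde t.$$

Let $\alpha=\tilde t+T_*-|\tilde x|$. By (4.1), $\Box\varphi$ is supported in $T_2\le\tilde t\le T_3$ and satisfies

$$|\Box\varphi|\lesssim\ell^{-1}\zeta^{2p'/p}\,\tilde t^{-\rho-1}\alpha^{s-1}.$$

We use the identities

$$(s-1)p'=-1+\frac\gamma{p-1},\qquad2\rho-(\rho+1)p'+\frac{\rho-s}{p-1}=-1.$$

Together with (4.2), they give

$$J\lesssim\ell^{-p'}\int_{T_2}^{T_3}\frac{d\tilde t}{\tilde t}\int_{T_*}^{2T_3}\alpha^{-1+\gamma/(p-1)}\,d\alpha\lesssim\ell^{2-p'}(\eta\ell)^{1/(p-1)}=\ell\varepsilon^p.$$

We conclude that

$$I\lesssim\ell\varepsilon^p.\tag{4.3}$$

*Step 3: a lower bound.* Apply Proposition 3.1 on $\Omega=\Omega(T_*,T_1)$, with $M=S+\delta_0$ and a small $\delta$. By uniqueness, (3.1) holds there for our solution $u$. Note that $\Theta^q\approx(\eta\ell)^{-1}$. This follows from (4.2) if $\gamma<0$, while for $\gamma\ge0$ both sides are comparable to one.

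Consider the region

$$\mathcal D=\{T_0<t<T_1,\ T_-<a<T_*/2\}\subset\Omega.$$

Uniformly on $\mathcal D$ we have $|x|/t\to1$, $d\to\infty$ and $\tau-d\to\infty$. There $\zeta=1$ and $\tilde t+T_*=t(y_0-y'\cdot\omega+o(1))$. Hence

$$\varphi\gtrsim t^{s-\rho}\,\Pi_y(\omega)\quad\text{on }\mathcal D.\tag{4.4}$$

We first compute the contribution of $V$. On $\mathcal D$ we have $dx\approx t^{2\rho}da\,d\omega$, and

$$V^p\,t^{s-\rho}\,t^{2\rho}=t^{-1}a^{-1-\gamma}(Kh)^p.$$

Change variables from $a$ to $\sigma(a)$, and note that $\sigma(T_*/2)\to\sigma_1$ by (4.2). Equation (1.3) then gives

$$\iint_{\mathcal D}V^p\,t^{s-\rho}\,\Pi_y\,dx\,dt\gtrsim\frac\ell\eta\,\big(X-o(1)\big),\qquad X=\int\big(h(\sigma_1)-h(S/2)\big)\Pi_y\,d\omega.\tag{4.5}$$

We next bound the other terms in (3.1). On $\mathcal D$ we have $\varepsilon|u_0|\lesssim\varepsilon T_-^{s-\rho}\,\mathfrak w=o(\varepsilon^p)\,\mathfrak w$, so the free wave can be absorbed into $z$. For any function $v$,

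$$|v|^pt^{s-\rho}\,dx\,dt=|v^\sharp|^p(\cosh d)^{-2\rho/q}(2a)^{-\gamma/q}\,d\tau\,d\mathrm{vol}_{\mathbb H^n}.$$

Also, for $m>p$,

$$\int_{d\le d_1+1}|v^\sharp|^p\,d\mathrm{vol}_{\mathbb H^n}\lesssim e^{2\rho d_1(1-p/m)}\|v^\sharp\|_{m,\infty}^p.$$

Consider the part of $\mathcal D$ where $(\tau,d)$ lies in a unit square centered at $(\tau_1,d_1)$. Taking $m=q$ and $m=q_\pm$, we see that the integral of $|v|^pt^{s-\rho}$ over this part is bounded by a constant times each of

$$\Theta^q\|v\|^p,\qquad\Theta^qM_0(v)^pe^{-2\rho\nu pd_1},\qquad\Theta^qM_1(v)^pe^{-2\rho\nu p(\tau_1-d_1)}.$$

Since $\tau+d=\log t+O(1)$ and $\tau-d=\log a+O(1)$, the region $\mathcal D$ is covered by $O(\ell^2)$ such parts. The two exponential factors tend to zero uniformly. Therefore

$$\iint_{\mathcal D}|\varepsilon^{-p}u-V|^p\,t^{s-\rho}\,dx\,dt\le\frac\ell\eta\,\big(C_{\sigma_1}\delta^p+o(1)\big).\tag{4.6}$$

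*Step 4: conclusion.* Combine (4.3)–(4.6) by Minkowski's inequality, using $\varepsilon^{p^2}/\eta=\varepsilon^p$. Passing to the limit along the sequence gives

$$X^{1/p_c}\le C+C_{\sigma_1,y}\,\delta,$$

where $C$ does not depend on $\sigma_1$, $y$ or $\delta$. Now let $\delta\to0$. Since $h(S/2)$ is bounded and $\int\Pi_y\,d\omega\le C$, it follows that $\int h(\sigma_1)\Pi_y\,d\omega$ is bounded uniformly in $\sigma_1<S$ and $y\in\mathbb H^n$. This contradicts Lemma 4.1. ∎

### The size of $S$

Let $\lambda_0=\lambda_0(s_c)$, so that $K1=\lambda_0$, and let $\bar h$ denote the mean of $h$ over the sphere. Since $K$ is symmetric and has a positive kernel, Jensen's inequality gives $\partial_\sigma\bar h\ge(\lambda_0\bar h)^{p_c}$. We also have $\partial_\sigma h\le(\lambda_0\|h\|_\infty)^{p_c}$. Hence

$$\frac1{(p_c-1)\,\lambda_0^{p_c}\,\|h_0\|_\infty^{p_c-1}}\le S\le\frac1{(p_c-1)\,\lambda_0^{p_c}\,\bar h_0^{\,p_c-1}}.\tag{4.7}$$

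In particular $S<\infty$ for all nonzero data. For radial data the two bounds coincide.

When $n=4$ we have $p_c=2$, $s_c=\frac12$ and $\lambda_0=2^{-1/2}$, so $S=2/h_0$ in the radial case. By dominated convergence, Plancherel's theorem and the Riemann–Lebesgue lemma,

$$2\pi^2h_0=\lim_{t\to\infty}\|u_0(t)\|_{L^2}^2=\tfrac12\big(\|f\|_{L^2}^2+\|(-\Delta)^{-1/2}g\|_{L^2}^2\big).$$

This proves (1.4).
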